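\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\ov}{\overline}
\newcommand{\pd}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\dbb}{\overline\partial_b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title[CR vector bundles on arbitrary hypersurfaces]{Local solvability and the CR vector bundle problem on arbitrary hypersurfaces in $\cc^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
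We find a geometric condition which is necessary and sufficient for the local solvability of $\dbb$ in degree one at a point of an arbitrary smooth real hypersurface in $\cc^3$. The same condition is necessary and sufficient for every CR vector bundle to have a CR frame near the point. Nothing is assumed about the Levi form or the type. The condition asks that the Levi form not change sign on CR orbits, and that no generalized complex curve which avoids the hypersurface meet its local polynomial hull. In $\cc^n$ it characterizes the validity of the Poincar\'e lemma in all the degrees $1,\dots,n-2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

Our main result is the following. Throughout, smooth means $C^\infty$.

\begin{thm}\label{t1}
Let $M$ be any smooth real hypersurface in $\cc^3$ and let $p\in M$. The following are equivalent.
\begin{itemize}
\item[a)] For every square matrix $\omega$ of smooth $(0,1)$-forms on $M$ near $p$ with $\dbb\omega=\omega\wedge\omega$, there is a smooth invertible matrix $A$ near $p$ with $\dbb A=-A\omega$.
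\item[b)] Every smooth $\dbb$-closed $(0,1)$-form near $p$ equals $\dbb u$ near $p$ for some smooth function $u$.
\item[c)] $M$ satisfies condition {\rm(P)} at $p$.
\end{itemize}
\end{thm}

Condition (P) makes sense for a hypersurface $M\subset\cc^n$. Two points of an open set $U\subset M$ are in the same \emph{orbit} of $U$ if they can be joined in $U$ by a piecewise smooth complex tangential curve. A \emph{local maximum set} in an open set $B\subset\cc^n$ is a relatively closed set $X\subset B$ such that no germ of a smooth strictly plurisubharmonic function has a local maximum on $X$; see S\l odkowski~\cite{Sl}. Complex curves and their limits are examples. Let $\widehat K$ denote the polynomial hull of $K$. We say that \emph{condition} (P) holds at $p$ if both of the following hold.
\begin{itemize}
\item[(P1)] There is a neighborhood $U$ of $p$ in $M$ such that on no orbit of $U$ does the Levi form take both positive and negative values.
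\item[(P2)] For every open neighborhood $B$ of $p$ in $\cc^n$ there is a compact neighborhood $K$ of $p$ in $M$ such that every local maximum set in $B$ which misses $M$ also misses $\widehat K$.
\end{itemize}
The name refers to the analogous condition of Nirenberg and Treves~\cite{NT} for a single vector field.

In a smooth frame $e$, a CR vector bundle is described by $\dbb e=\omega e$, where $\dbb\omega=\omega\wedge\omega$. The frame $Ae$ is CR exactly when $\dbb A=-A\omega$. So a) says that all CR vector bundles are trivial near $p$, and b) says the same of line bundles. \emph{In dimension five the non-linear problem therefore has no obstruction other than the linear one.} We deduce Theorem~\ref{t1} from a result valid in all dimensions.

\begin{thm}\label{t2}
Let $M$ be a smooth real hypersurface in $\cc^n$, $n\geq3$. The Poincar\'e lemma for $\dbb$ on germs of smooth $(0,q)$-forms at $p$ holds for all $1\leq q\leq n-2$ if and only if {\rm(P)} holds at $p$. In that case {\rm a)} holds too.
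\end{thm}

The condition is simpler at a \emph{minimal} point, that is, a point through which $M$ contains no germ of a complex hypersurface.

\begin{cor}\label{c3}
Let $p$ be minimal. Then {\rm(P)} holds at $p$ if and only if $M$ is pseudoconvex from one side near $p$, and $M$ contains no germ of a local maximum set through $p$. If $M$ is also real analytic, then {\rm(P)} holds if and only if $M$ is pseudoconvex near $p$ and contains no germ of a complex curve through $p$.
\end{cor}

At other points the answer is more delicate. For integers $k,l\geq1$, the hypersurface
\begin{equation}\label{ex}
\IM w=(\RE w)^k|z_1|^2+(\RE w)^l|z_2|^2
\end{equation}
satisfies a) and b) at the origin if and only if $k=l$; see Example~\ref{e9}.

\medskip

Here is an outline of the proof. The necessity of (P) comes from a Koszul complex applied to the Bochner--Martinelli form. For the sufficiency, we extend $\omega$ to $\cc^n$ so that its curvature $F=\db\omega-\omega\wedge\omega$ vanishes to infinite order on the local hull $\widehat K$. We then solve for $A$ on shrinking Stein neighborhoods of $\widehat K$.

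The main difficulty is that (P) is purely qualitative. The set $\widehat K\setminus M$ may have infinitely many components, on both sides of $M$, with no uniform geometry, while $F$ is only known to be smaller than each power of the distance to $M$. We show that (P) improves itself to a polynomial estimate. Namely, there is a H\"older continuous plurisubharmonic function $\Psi\geq0$ on the complement of $M$, supported near $p$, with
$$
\Psi\geq\dist(\cdot,M)^{0.95}\quad\text{on }\widehat K\setminus M.
$$
It is essential that the exponent is less than one. We then remove the curvature by sweeping through the level sets of $\Psi$. No homotopy formula is used. Each Newton step is a least squares problem whose residual is almost harmonic, and hence concentrated near the edge of the domain.

\medskip

Let us recall earlier work. At points where the Levi form is non-degenerate, the degrees in which the Poincar\'e lemma holds were found by Andreotti--Hill~\cite{AH} and Andreotti--Fredricks--Nacinovich~\cite{AFN}; see also Henkin~\cite{He}. Shaw~\cite{Sh} and Michel--Shaw~\cite{MS} proved local solvability on weakly pseudoconvex hypersurfaces under further assumptions. Necessary conditions at degenerate points are due to Cordaro--Treves~\cite{CT} and Hill--Nacinovich~\cite{HN}. For structures of corank one, solvability was characterized by Cordaro--Hounie~\cite{CH}. We know of no published characterization in an intermediate degree for hypersurfaces with arbitrary Levi form. A global relative of our necessity statement, for domains with holes, is in Fu--Laurent-Thi\'ebaut--Shaw~\cite{FLS}.

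Webster~\cite{We} proved a) for strongly pseudoconvex $M$ when $n\geq4$. The regularity of $A$ was improved by Ma--Michel~\cite{MM} and Gong--Webster~\cite{GW1,GW2}. These proofs rest on Henkin's homotopy formula, which is not available for $n=3$ by Nagel--Rosay~\cite{NR}, and dimension five is left open in \cite{GW1,GW2}. For non-trivial bundles in Lorentzian signature see Brinkschulte--Hill~\cite{BH}. Unlike \cite{GW2}, we do not study finite regularity.

Several ideas are borrowed. Extending the structure to one side of $M$ is Catlin's approach to the embedding problem~\cite{Ca2}. Section~\ref{s3} is a quantitative form of arguments of Tr\'epreau~\cite{Tr} and Tumanov~\cite{Tu}. We also use the duality between hulls and currents of Duval--Sibony~\cite{DS}, the exhaustion functions of Diederich--Forn\ae ss~\cite{DF}, Agmon's weighted estimates~\cite{Ag}, and Dufresnoy's method of shrinking neighborhoods~\cite{Du}.

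\section{Notation and local maximum sets}\label{s2}

Write $\zeta=(z,w)\in\cc^{n-1}\times\cc$, $w=s+iy$, and $\zeta+it=(z,w+it)$. Take $p=0$. After a linear change of coordinates, a dilation, and a cutoff outside the unit ball, $M=\{\rho=0\}$, where
$$
\rho=y-\phi(z,s),\quad \phi\in C_0^\infty(\rr^{2n-1}),\quad \phi(0)=0,\quad \|\phi\|_{C^4}\leq\kappa^2.
$$
Here $\kappa>0$ is a small constant depending only on $n$. Let $B_a$ be the open ball of radius $a$ about $0$, and set
$$
\Omega=\{\rho>0\},\quad \pi(\zeta)=\zeta-i\rho(\zeta)\in M,\quad M_a=M\cap\ov B_a,\quad Y_a=\widehat{M_a}.
$$
Each statement about $\Omega$ has a counterpart for $\{\rho<0\}$, which we use freely. We write $Hf$ for the complex Hessian of $f$, and psh for plurisubharmonic. The Levi form $\cL$ is the restriction of $-H\rho$ to $T^{1,0}M$. Constants $C$ do not depend on $\kappa$. The symbol $O(t^\infty)$ means $O(t^m)$ for every $m$.

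The level sets of $\rho$ are translates of $M$. Hence $-H\rho(v)\geq-C\kappa^2|\pd\rho(v)||v|$ at every $\zeta$ with $\cL_{\pi(\zeta)}\geq0$. At such points of $\Omega$ near $0$, the function $\tau=-\log\rho+|\zeta|^2$ therefore satisfies
\begin{equation}\label{tau}
H\tau(v)\geq0.99\,|\pd\tau(v)|^2+\tfrac12|v|^2.
\end{equation}
In particular $-e^{-0.99\tau}$ has non-negative Hessian there.

We use the following known facts.
\begin{itemize}
\item[(R)] If $K\subset\{\rho\leq t\}$ is compact, then $\widehat K\cap\{\rho>t\}$ lies in the hull of $\widehat K\cap\{\rho=t\}$. This is Rossi's local maximum principle~\cite{Ro}.
\item[(BT)] For each neighborhood $U$ of $0$ in $M$ there is $a>0$ such that all continuous CR functions on $U$ are uniform limits of polynomials on $M_a$ (Baouendi--Treves~\cite{BT}).
\item[(L)] If $\cL_x$ has a positive eigenvalue, the hull of any neighborhood of $x$ in $M$ contains all points of $\Omega$ near $x$ (Lewy; see \cite{BER}).
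\end{itemize}
Also, an orbit is either open or an immersed complex hypersurface~\cite{BER}. It is open if $\cL\neq0$ at one of its points.

\begin{lemma}\label{formal}
{\rm(i)} If $\dbb\omega=\omega\wedge\omega$, then $\omega$ has a smooth extension with $\db\omega-\omega\wedge\omega$ flat on $M$. A $\dbb$-closed form $f$ has an extension with $\db f$ flat on $M$.

{\rm(ii)} If $f$ is smooth and $\db$-closed on $\ov\Omega\cap B_a$, and $f=\dbb u$ on $M\cap B_a$, then $u$ has an extension with $f-\db u$ flat on $M$.
\end{lemma}
\begin{proof}
This is the formal Cauchy problem of \cite{AH}. For any extension, the error has the form $\rho^k(\db\rho\wedge\alpha+\rho\beta)$ with $k=0$. Correcting the extension by $\pm\rho^{k+1}\alpha/(k+1)$ turns the error into $\rho^{k+1}\beta'$. The error is $\db$-closed up to a linear expression in itself, so $\db\rho\wedge\beta'=0$ on $M$. Thus $k$ increases by one. Apply Borel's lemma.
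\end{proof}

\begin{lemma}\label{lms}
Let $B$ be a ball.

{\rm(i)} The closure in $B$ of a union of local maximum sets in $B$ is a local maximum set.

{\rm(ii)} If $X$ is a local maximum set in $B$ and $\zeta_0\in X$, there is an $(n,n-1)$-current $S$ on $B$, supported in $X$, with $\db S=\delta_{\zeta_0}$.

{\rm(iii)} Let $Z$ be a relatively closed union of orbits of $M\cap B_{2a}$ on which $\cL\leq0$. Then $(Z+i[0,\infty))\cap B_a$ is a local maximum set in $B_a$.
\end{lemma}
\begin{proof}
(i) A local maximum of a strictly psh function can be made strict. It then produces a local maximum on any member of the union which passes close enough.

(ii) Let $B=B_a$, let $f\in C_0^\infty(B)$ be real, and let $A>\sup_X|Hf|$. Then $f+A|\zeta|^2$ has no local maximum on $X$, so $f(\zeta_0)\leq Aa^2$. Thus $|f(\zeta_0)|\leq C\sup_X|\pd\db f|$ for all test functions. By the Hahn--Banach theorem, $f(\zeta_0)=\langle T,\pd\db f\rangle$ for a current $T$ supported in $X$. Take $S=\pm\pd T$.

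(iii) Suppose a strictly psh $g$ has a local maximum on this set at $x+it$, $x\in Z$. The orbit of $x$ cannot be a complex hypersurface. So it is open, and then $t=0$. Now $dg=-c\,d\rho$ at $x$ with $c\geq0$, and $Hg+cH\rho\leq0$ on $T^{1,0}_xM$. This contradicts $\cL_x\leq0$.
\end{proof}

\section{Analytic discs and the thickness of the hull}\label{s3}

Let $b>0$ be small and let $x=(z_x,w_x)\in M\cap B_b$. We measure how far $M$ is from containing a complex hypersurface through $x$ by
$$
t_b(x)=\inf_h\ \sup_{|z|<b}|\rho(z,h(z))|,
$$
where $h$ runs over the holomorphic functions on $\{|z|<b\}$ with $h(z_x)=w_x$. A constant $h$ shows that $t_b(x)\leq2\kappa^2b$.

Let $f\colon\cc\to\cc^{n-1}$ be a polynomial with $f(0)=0$ and $\|f\|<4b$, where $\|f\|$ is the H\"older $\frac12$-seminorm on the closed unit disc $\ov\Delta$. Let $\mathcal T$ be the Hilbert transform on the circle, normalized to have mean zero. Bishop's equation
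$$
s=\RE w_x-\mathcal T\phi(z_x+f,s)
$$
is solved by contraction in $C^{1/2}(\pd\Delta)$. It gives an analytic disc $A_f=(z_x+f,w_f)$ with boundary in $M_{10b}$ and center $x+i\ell(f)$, $\ell(f)\in\rr$. By the implicit function theorem, $w_f\in C^{1/2}$ has bounded derivatives of every order with respect to $(x,f)$. For $f_\mu(\lambda)=f(\mu\lambda)$ and $|\mu|=1$ we have $A_f(\mu)=A_{f_\mu}(1)$. Hence $A_f$ is smooth on $\ov\Delta$, with uniform bounds when $f$ is linear. The values $\ell(f)$ form an interval $I_b(x)\ni0$, and
$$
x+iI_b(x)\subset Y_{10b}.
$$

\begin{lemma}\label{disc}
{\rm(i)} There is $c_b>0$ such that $|I_b(x)|\geq c_b\,t_b(x)^{1.01}$ for all $x\in M\cap B_b$. If $I_b(x)=\{0\}$, then $M$ contains the graph of a holomorphic function over $\{|z|<b\}$ passing through $x$.

{\rm(ii)} If $I_b(x)\neq\{0\}$, then $Y_{10b}$ contains a one-sided neighborhood of $x$. Moreover, there are discs $A_f$ with $\ell(f)\neq0$ and $\max|\rho\circ A_f|$ arbitrarily small.
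\end{lemma}
\begin{proof}
Since $2i\rho_w=1-i\phi_s$ is close to $1$, there is a function $\nu>0$ on the circle such that $\beta=2i\nu\rho_w\circ A_f$ extends holomorphically to $\Delta$. Explicitly, $\beta=\exp(i\theta-\mathcal T\theta)$ with $\theta=\arg(1-i\phi_s\circ A_f)$. Put $\alpha=2i\nu\rho_z\circ A_f$. A variation $\dot f$ of $f$ produces variations $\dot w,\dot\ell$ with
\begin{equation}\label{var}
\IM(\alpha\cdot\dot f+\beta\dot w)=0\ \text{ on }\pd\Delta,\qquad\dot w(0)=i\dot\ell.
\end{equation}
So the mean of $\IM(\alpha\cdot\dot f)$ is $O(|\dot\ell|)$.

(i) Here constants may depend on $b$ and $\phi$. Let $f(\lambda)=\lambda(z-z_x)$ with $|z|<b$, so that $\|f\|<3b$. Put $\eta=|I_b(x)|^{0.999}$. Interpolating between $|\ell|\leq|I_b(x)|$ and the bounds for the higher derivatives of $\ell$, we get $|\dot\ell|\leq C\eta\|\dot f\|$. Take $\dot f=\lambda^kv$ with $k\geq1$ and $v\in\cc^{n-1}$. It follows that the Fourier coefficient of $\alpha$ of index $-k$ is $O(k\eta)$. It is also $O(k^{-m})$ for every $m$. Hence $\alpha$ differs from the boundary value of a holomorphic map $\alpha_+$ by $O(\eta^{0.999})$ in $C^1(\pd\Delta)$.

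Now let $\dot f=\lambda v$, $|v|=1$. By \eqref{var}, the holomorphic function $\alpha_+\cdot\dot f+\beta\dot w$ has imaginary part $O(\eta^{0.999})$ in $C^1(\pd\Delta)$, and its value at $0$ is $O(\eta)$. So it is $O(\eta^{0.999})$, and
$$
\rho_z\cdot v+\rho_w\dot w(1)=O(\eta^{0.999})\quad\text{at }A_f(1).
$$
The function $k(z)=w_f(1)$ has its graph in $M$, and it satisfies $k(z_x)=w_x$ and $dk(v)=\dot w(1)$. Thus $\db k=O(\eta^{0.999})$. By the sup-norm estimate for $\db$ on a ball, $k$ is within $O(\eta^{0.999})$ of a holomorphic function. This proves (i).

(ii) If $\ell(f)\neq0$, the same $f$ serves for all base points near $x$, and the corresponding segments fill a one-sided neighborhood. Next, let $R<4b$ be the infimum of $\|f\|$ over all $f$ with $\ell(f)\neq0$. Suppose $\|f\|<R$. Then $\dot\ell=0$ for all variations, so $\alpha$ extends holomorphically. By \eqref{var}, $\rho_z\cdot\dot f+\rho_w\dot w=0$ on the circle. This applies to $f_\mu$ for all $|\mu|\leq1$. Therefore the map $\mu\mapsto A_{f_\mu}(1)\in M$, whose $z$-component is $z_x+f(\mu)$, is holomorphic. It agrees with $A_f$ on the circle, so $A_f(\ov\Delta)\subset M$. Hence $\max|\rho\circ A_f|\leq C(\|f\|-R)$ for $\|f\|\geq R$, and (ii) follows.
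\end{proof}

\section{Necessity of condition (P)}\label{s4}

In this section we assume that the Poincar\'e lemma holds at $0$ in the degrees $1\leq q\leq n-2$.

Let $U$ be a neighborhood of $0$ in $M$, and let $U_k\subset U$ be a basis of neighborhoods. The pairs $(f,u)$, with $f$ closed on $U$ and $\dbb u=f$ on $U_k$, form a Fr\'echet space. The projections of these spaces cover the Fr\'echet space of closed $(0,q)$-forms on $U$. By the Baire and open mapping theorems, one of the projections is onto and open. Thus \emph{all closed forms on $U$ are exact on one neighborhood $U'$, with estimates.} This has the following consequence.
\begin{itemize}
\item[(A)] For each $a$ there is $a'$ such that every smooth $\db$-closed $(0,q)$-form $f$ on $\ov\Omega\cap B_a$, $1\leq q\leq n-2$, is $\db$ of a smooth form on $\ov\Omega\cap B_{a'}$.
\end{itemize}
Indeed, by Lemma~\ref{formal} we may assume that $f$ is flat on $M$. Then we extend $f$ by zero and solve on a ball.

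For a point $\zeta_0$, let $\iota$ denote contraction with $\sum(\zeta^j-\zeta_0^j)\pd/\pd\zeta^j$. Then $\iota^2=0$ and $\iota\db=-\db\iota$.

\begin{lemma}\label{kos}
For each small $a$ there is $a'>0$ with the following property. Let $-t<\rho(\zeta_0)<0$ and $G=B_a\cap\{\rho>-t\}$. Suppose that $S$ is an $(n,n-1)$-current on $G$, supported in $\{\rho<0\}$, such that $\db S=\delta_{\zeta_0}$ and $\iota S$ is $\db$-exact on $G$. Then $\zeta_0\notin Y_{a'}$.
\end{lemma}
\begin{proof}
The radii $a>a_1>a_2$ below depend only on $a$, and $a'$ is much smaller than they are. We may assume $\zeta_0\in\ov B_{a'}$. Put $b_1=\pd\log|\zeta-\zeta_0|^2$ and $b_k=b_1\wedge(\db b_1)^{k-1}$. As currents,
$$
\iota b_1=1,\qquad\iota b_{k+1}=\db b_k\ \ (k<n),\qquad\db b_n=c\,\delta_{\zeta_0}.
$$
The closed current $b_n-cS$ is cohomologous on $G$ to a smooth form $\sigma_n$. By hypothesis $\iota\sigma_n$ is exact, so $\iota\sigma_n=\db\sigma_{n-1}$ with $\sigma_{n-1}$ smooth. Fix $t_1$ with $-\rho(\zeta_0)<t_1<\min(t,2a')$. Applying (A) to a translate of $\ov\Omega$, we solve in turn
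$$
\iota\sigma_{k+1}=\db\sigma_k,\qquad k=n-2,\dots,1.
$$
Then $f=\iota\sigma_1$ is holomorphic on $G_1=B_{a_1}\cap\{\rho>-t_1\}$, and $f(\zeta_0)=0$.

Off the support of $S$ we have $b_n-\sigma_n=\db c_n$ with $c_n$ smooth. Applying (A) on $\ov\Omega$, we solve in turn
$$
b_k-\sigma_k+\iota c_{k+1}=\db c_k,\qquad k=n-1,\dots,2.
$$
Then $g=b_1-\sigma_1+\iota c_2$ is a $\db$-closed smooth $(1,0)$-form on $\ov\Omega\cap B_{a_2}$, and $\iota g=1-f$.

The domain $G_1$ is star-shaped about $(0,ia_1/2)$, so $f$ is a locally uniform limit of polynomials on $G_1$. By (BT), the coefficients of $g$ are limits of polynomials on $M_{a'}$. Substituting these polynomials in $1-f-\iota g$, we get a polynomial which is close to $0$ on $M_{a'}$ and close to $1$ at $\zeta_0$.
\end{proof}

\begin{prop}\label{nec}
Condition {\rm(P)} holds at $0$.
\end{prop}
\begin{proof}
Fix $a$, and let $a'$ serve in Lemma~\ref{kos} for both sides of $M$. Let $X$ be a local maximum set in $B_a$ which misses $M$, and let $\zeta_0\in X$. We may assume $X\subset\{\rho<0\}$. For the current $S$ of Lemma~\ref{lms}(ii), $\iota S$ is closed on $B_a$, hence exact. So $\zeta_0\notin Y_{a'}$. This proves (P2).

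Let $U'$ correspond to $U=M\cap B_a$ as above. Choose $b$ so that $10b\leq a'$ and the CR functions on $U'$ are limits of polynomials on $M_{10b}$. By (P2), choose $a''<b$ so that $Y_{a''}$ misses all local maximum sets in $B_b$ which miss $M$. We claim that
\begin{equation}\label{noint}
\text{no point of $M$ is an interior point of $Y_{a''}$.}
\end{equation}

Suppose $x$ is such a point. If $I_b(x)=\{0\}$, small translates of the graph in Lemma~\ref{disc}(i) contradict the choice of $a''$. So for every $t>0$ there is a disc $A=A_f$ with $|\rho\circ A|<t$ and with center $\zeta_1\notin M$. Say $\zeta_1\in\Omega$. Let $m$ be the image under $A$ of normalized arc length. The Cauchy--Pompeiu formula gives a current $S$ supported in $A(\ov\Delta)$ with $\db S=\delta_{\zeta_1}-m$.

The measure $(\zeta^j-\zeta_1^j)m$ annihilates polynomials, hence all CR functions on $U'$. For $v\in C^\infty(U)$, solve $\dbb u=\dbb v$ on $U'$ with estimates. Since $v-u$ is CR, the integral of $v$ against this measure is bounded by a continuous seminorm of $\dbb v$. By the Hahn--Banach theorem,
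$$
(\zeta^j-\zeta_1^j)m=\db T_j
$$
for a current $T_j$ on $\cc^n$ with compact support in $M$. Then $(\zeta^j-\zeta_1^j)S+T_j$ is closed on $\cc^n$, so $(\zeta^j-\zeta_1^j)S$ is exact on $\Omega$. The translate of $S$ by $-it$ now satisfies the hypotheses of Lemma~\ref{kos} with $\zeta_0=\zeta_1-it$. Thus $\zeta_0\notin Y_{a'}$, although $|\zeta_0-x|<t$. For small $t$ this is a contradiction, and \eqref{noint} follows.

Let $b'=a''/10$, and let $O$ be an open orbit of $M\cap B_{b'}$. By Lemma~\ref{disc}(i), $I_{b'}(x)\neq\{0\}$ for every $x\in O$. So $Y_{a''}$ contains a one-sided neighborhood of each $x\in O$. By \eqref{noint} the side is unique, and since $O$ is connected, it is the same for all $x\in O$. By (L), the Levi form does not take both signs on $O$. It vanishes on the orbits which are not open. This proves (P1).
\end{proof}

\section{Lenses}\label{s5}

In sections \ref{s5}--\ref{s8} we assume (P). Fix a small $a_0$ such that (P1) holds for $U=M\cap B_{4a_0}$. Let $M^+$ be the union of the orbits of $U$ on which $\cL$ takes a positive value, and define $M^-$ likewise. These sets are open and disjoint, and $\cL\geq0$ on $M^+$. Thus \eqref{tau} holds on
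$$
D=\Omega\cap B_{2a_0}\cap\pi^{-1}(M^+).
$$
We first enclose the hull in a \emph{lens} $\Lambda$, the region above which is pseudoconvex.

\begin{lemma}\label{lens}
Let $0<a<a_0$. There exist $a'\in(0,a)$, a $\kappa$-Lipschitz function $u\geq\phi$ on $\rr^{2n-1}$, and a psh function $\Psi$ on $\Omega$ with the following properties, where $d=u-y$ and $\Lambda=\{\phi<y<u\}$.

{\rm(i)} $\Lambda\subset D\cap B_{2a}$. An analytic disc in $\ov\Omega$ with boundary outside $B_{2a}$ misses $\Lambda$.

{\rm(ii)} $d\geq0$ on $Y_{a'}$, and $\pi(Y_{a'}\cap\{\pm\rho>0\})\subset M^\pm$.

{\rm(iii)} $\Psi=0$ off $\Lambda$, and $d^{1.01}\leq\Psi\leq Cd^{1.01}$ on $\Lambda$. The Lipschitz constant of $\Psi$ is at most $C$. Here $C$ is an absolute constant.
\end{lemma}
\begin{proof}
By Lemma~\ref{lms}(i) there is a largest local maximum set $X$ in $B_a$ which is contained in $\ov\Omega$. Put
$$
X^*=X\cup(\ov\Omega\setminus B_a),\quad\Gamma=\{y\geq\kappa|(z,s)|\},\quad E=\{\zeta\colon\zeta+\Gamma\subset X^*\}.
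$$
Since $E$ is closed and $E+\Gamma\subset E$, we have $E=\{y\geq u\}$ for a $\kappa$-Lipschitz function $u\geq\phi$.

If an analytic disc in $\ov\Omega$ has its boundary in $X^*$, then its union with $X$ is a local maximum set in $B_a$. So the disc lies in $X^*$. Applying this to the translates of a disc by $\Gamma$, we find that
\begin{equation}\label{kont}
\text{an analytic disc in $\ov\Omega$ with boundary in $E$ lies in $E$.}
\end{equation}
By the Hartogs figure criterion, $B\cap\{y>u\}$ is pseudoconvex for every ball $B\subset\Omega$.

(i) Let $\zeta\in\ov\Omega\setminus E$, and choose $\gamma\in\Gamma$ with $\zeta+\gamma\notin X^*$. The set $X^*$ contains every hyperplane $w=\rm const$ on which $y\geq\kappa^2a$. Hence $\zeta+\gamma\in B_a$ and $\rho(\zeta+\gamma)\leq2\kappa^2a$. As $\rho(\zeta+\gamma)\geq\kappa|\gamma|/2$, we get $|\gamma|\leq4\kappa a$ and $\zeta\in B_{2a}$. Let $Z=U\setminus M^+$. By Lemma~\ref{lms}(iii), $X$ contains $(Z+i[0,\infty)+\gamma)\cap B_a$. So $\pi(\zeta)\notin Z$. Together with \eqref{kont}, this proves (i).

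(ii) Let $a'<a/4$ be given by (P2) for $B_{a/2}$. Suppose $\zeta\in Y_{a'}$ and $d(\zeta)<0$. Then $\zeta-it\in X$ for a small $t>0$. The set $(X+it)\cap B_{a/2}$ misses $M$ and contains $\zeta$, a contradiction. So $d\geq0$ on $Y_{a'}$. If $\zeta\in Y_{a'}\cap\Omega$, it follows that there are points of $\Lambda$ above $\pi(\zeta)$, and so $\pi(\zeta)\in M^+$. The same argument applies on the other side.

(iii) Put $N=1.01$, and fix $c\in(0,1/8)$ with $2^{-N}c^{1-N}\geq2\cdot3^N$. We may assume $\kappa<c/100$. For $\zeta\in\Lambda$ and $t\geq2d(\zeta)$, set
$$
\delta_t(\zeta)=\dist(\zeta,\{d\geq t\}),\qquad g_t=t^N\bigl(\log(t/\delta_t)-c\bigr),\qquad\Psi=\sup_{t\geq2d}g_t.
$$
Since $(t-d)/\sqrt{1+\kappa^2}\leq\delta_t\leq t-d$, we have
$$
d/t\leq\log(t/\delta_t)\leq2d/t+\kappa^2.
$$
Therefore $g_t\leq0$ for $t\geq4d/c$, and $g_t\leq(3d)^N$ for $t\leq3d$, while $g_t\geq2(3d)^N$ for $t=d/(2c)$. So $d^N\leq\Psi\leq Cd^N$. Moreover, near a point $\zeta_0\in\Lambda$ with $d(\zeta_0)=d_0$, the supremum may be taken over the fixed interval $\frac52d_0\leq t\leq5d_0/c$.

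For such $t$ we have $u>\phi$ on the ball $B(\zeta_0,3t)$, because $u-\phi>d_0$ at $\zeta_0$ and $30\kappa<c$. The set $\{d<t\}$ is a translate of $\{y>u\}$. Its intersection with this ball is therefore locally pseudoconvex, hence pseudoconvex. So $g_t$ is psh near $\zeta_0$. Also $|\nabla g_t|\leq t^N/\delta_t\leq C$. Thus $\Psi$ is psh on $\Lambda$ with bounded gradient, and so is its extension by zero to $\Omega$.
\end{proof}

\section{A plurisubharmonic barrier on the hull}\label{s6}

We now make the inequality $d\geq0$ of Lemma~\ref{lens}(ii) quantitative. Let $h$ be holomorphic on $\{|z|<b\}$, with $|\rho|\leq t$ on its graph. Then
\begin{equation}\label{graph}
|\rho(z,w)-\IM(w-h(z))|\leq t+\kappa^2|\RE(w-h(z))|.
\end{equation}
If $h'$ is a second such function, then $h'-h$ omits the values $\pm3it$. So Schottky's theorem gives, on the ball $\{|z|\leq3b/4\}$,
\begin{equation}\label{schot}
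\min|h'-h|\leq20t\quad\Longrightarrow\quad\max|h'-h|\leq Ct.
\end{equation}
In particular, if $t\leq4\kappa^2b$ and the graph of $h$ passes through $x\in M$ with $|z_x|\leq b/2$, comparison with a constant gives
\begin{equation}\label{slope}
|h-w_x|\leq C\kappa^2b,\qquad|\nabla h|\leq1\qquad\text{for }|z|\leq b/2.
\end{equation}

\begin{lemma}\label{margin}
In Lemma~\ref{lens}, put $b=a'/10$. There is $c>0$ such that $d\geq c\rho^{1.01}$ on $Y_{b/2}\cap\Omega$.
\end{lemma}
\begin{proof}
Let $\zeta=x+ir\in Y_{b/2}$ with $x\in M$ and $r>0$. Suppose that the graph of $h$ passes through $x$, and that $|\rho|\leq2t$ on it for some $t>0$. Put $\xi=(w-h(z))/(10t)$. By \eqref{graph}, $|\IM\xi|\leq\frac15+\kappa^2|\RE\xi|$ on $M_{b/2}$. Hence on $M_{b/2}$
\begin{equation}\label{gauss}
|e^{-\xi^2}|\leq1.1,\qquad\text{and}\qquad|e^{-\xi^2}|\leq0.1\ \text{ where }|\RE\xi|\geq2.
\end{equation}
The first inequality persists at $\zeta$, so $r\leq4t$. In particular $t_b(x)>0$, and from now on we take $t=t_b(x)$.

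Consider the connected set
$$
V=\{(z,w)\in M\colon|z|\leq b/2,\ |\RE\xi|\leq3\},
$$
which lies in $B_b$ by \eqref{slope}. We claim that $t_b\geq t/4$ on $V$. Otherwise some graph $w=h'(z)$ through a point of $V$ has $|\rho|<t/4$. By \eqref{schot}, the number $e=h'(z_x)-w_x$ satisfies $|e|\leq Ct$. The graph of $h'-e$ passes through $x$, and on it $|\rho|\leq t/2+2\kappa^2|e|\leq3t/4$. This contradicts the definition of $t$.

By Lemma~\ref{disc}(i), $|I_b(x')|\geq c_b(t/4)^{1.01}$ for $x'\in V$. By Lemma~\ref{lens}(ii), $V\subset M^+\cup M^-$ and $x\in M^+$. Hence $V\subset M^+$, and $I_b(x')\subset[0,\infty)$ for $x'\in V$. Thus
$$
V+i[0,5\epsilon]\subset Y_{10b},\qquad\epsilon=c't^{1.01}\leq t,
$$
where $c'>0$ does not depend on $\zeta$. Consider the holomorphic map
$$
\Theta(z,w)=\bigl(z,\ w+i\epsilon(2e^{-\xi^2}-1)\bigr).
$$
By \eqref{gauss}, it moves the points of $M_{b/2}$ by at most $4\epsilon$, and it sends those with $|\RE\xi|\geq2$ into $\{\rho<0\}$. So $\Theta(M_{b/2})\subset Y_{10b}\cup K$, where $K=\ov B_{10b}\cap\{\rho\leq0\}$. Hence $\Theta(\zeta)\in\widehat K$. But $\Theta(\zeta)=\zeta+i\epsilon'$ with $\epsilon'\geq\epsilon$. By (R), $\Theta(\zeta)\in Y_{10b}=Y_{a'}$. So $d(\zeta)\geq\epsilon\geq c'(r/4)^{1.01}$.
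\end{proof}

So far we only have $\Psi\geq c\rho^{1.03}$ on the hull. The next step brings the exponent below one.

\begin{prop}\label{barrier}
Let $0<a<a_0$. There exist $a_*>0$ and a psh function $\Psi\geq0$ on $\Omega$ such that $\{\Psi>0\}\subset D\cap B_{2a}$ and
$$
|\Psi(\zeta)-\Psi(\zeta')|\leq C|\zeta-\zeta'|^{1/4},\qquad\Psi\geq\rho^{0.95}\ \text{ on }Y_{a_*}\cap\Omega.
$$
The constant $C$ does not depend on $a$.
\end{prop}
\begin{proof}
Let $\Lambda_1,d_1,\Psi_1,a'$ be given by Lemma~\ref{lens} for the radius $a$, and put $b=a'/10$. Let $\Lambda_2,d_2,\Psi_2$ be given by the same lemma for the radius $b/4$, so that $\Lambda_2\subset B_{b/2}$. Let $a_*$ be sufficiently small, and let $\zeta=x+ir\in Y_{a_*}\cap\Omega$, $x\in M$. Then $x\in M^+$. Put $t=r^{0.9}$.

\emph{Case 1: $t_b(x)\geq t$.} By Lemmas~\ref{disc}(i) and \ref{lens}(ii), $d_1(\zeta)\geq c_bt^{1.01}-r\geq r^{0.92}$. Hence $\Psi_1(\zeta)\geq r^{0.95}$.

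\emph{Case 2: $t_b(x)<t$.} Take a holomorphic graph $w=h(z)$ over $\{|z|<b\}$ through $x$ on which $|\rho|\leq t$. Put $\xi=w-h(z)$. By \eqref{graph}, a level set of $\xi$ on which $\IM\xi\geq t+\kappa^2|\RE\xi|$ lies in $\ov\Omega$. By Lemma~\ref{lens}(i), it misses $\Lambda_2$. Using \eqref{graph} once more for the lower bound, we get on $\Lambda_2$
$$
|\IM\xi|\leq t+\kappa^2|\RE\xi|,\qquad d_2\leq2t+2\kappa^2|\RE\xi|.
$$
So the pluriharmonic function $q=\RE(\xi^2)+4t^2$ satisfies $q\geq\frac12(|\xi|^2+t^2)$ and $\Psi_2\leq C\sqrt q$ on $\Lambda_2$. Define
$$
\Psi_\zeta=r^{-1/2}\max\{\Psi_2-r^{-2/3}q,\ 0\}\quad\text{on }\Lambda_2,
$$
and $\Psi_\zeta=0$ on the rest of $\Omega$. This function is psh on $\Omega$. Where it is positive, $|\xi|\leq\sqrt{2q}\leq Cr^{2/3}$. With \eqref{slope}, this gives $\Psi_\zeta\leq Cr^{1/6}$ and $|\nabla\Psi_\zeta|\leq Cr^{-1/2}$. Hence the H\"older $\frac14$-seminorm of $\Psi_\zeta$ is at most $C$. By Lemma~\ref{margin}, $\Psi_2(\zeta)\geq2r^{1.1}$, whereas $r^{-2/3}q(\zeta)\leq4r^{1.13}\leq r^{1.1}$. Thus $\Psi_\zeta(\zeta)\geq r^{0.6}$.

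Let $\Psi$ be the supremum of $\Psi_1$ and all the $\Psi_\zeta$.
\end{proof}

\section{Weighted estimates and one step of the extension}\label{s7}

By a \emph{connection} on an open subset of $\cc^n$ we mean a square matrix $\omega$ of continuous $(0,1)$-forms whose curvature $F=F(\omega)=\db\omega-\omega\wedge\omega$ is continuous. For a matrix $u$ of $(0,q)$-forms, put $\db_\omega u=\db u-\omega\wedge u+(-1)^qu\wedge\omega$. As currents,
\begin{equation}\label{bianchi}
\db_\omega F=0,\quad\db_\omega^2u=u\wedge F-F\wedge u,\quad F(\omega+\mu)=F+\db_\omega\mu-\mu\wedge\mu.
\end{equation}

We write $|u|$ for the Euclidean norm. For a K\"ahler metric $G$ and a function $\Phi$, put
$$
\|u\|_{G,\Phi}^2=\int|u|_G^2\,e^{2\Phi}\,dV_G.
$$
For $(0,q)$-forms this norm increases with $G$, and $\|u\|^2_{CG,\Phi}\leq C^n\|u\|^2_{G,\Phi}$ for $C\geq1$. Suppose that $H\Phi\geq G\geq\frac12|\cdot|^2$. For compactly supported $(0,q)$-forms, the Bochner--Kodaira--Nakano inequality \cite[Ch.~VII]{De} reads
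$$
\|\db u\|^2+\|\db^*u\|^2\geq2(n-q)\|u\|^2.
$$
Put $\cD=\db_\omega+\db_\omega^*$. It follows that there is $c_0>0$, depending only on $n$ and the size of the matrices, such that for $|\omega|\leq2c_0$
\begin{equation}\label{basic}
\|u\|_{G,\Phi}\leq\|\cD u\|_{G,\Phi}
\end{equation}
whenever $u$ is a compactly supported $W^{1,2}$ sum of $(0,q)$-forms with $q\leq n-1$.

A \emph{weight} is a smooth convex function $g$ on $[0,\infty)$ with $1\leq g'(t)\leq1+t$. On $D$ we write $g$ for $g(\tau)$. Let $L\geq1$. A smooth psh function $\psi$ on $D$ is \emph{$L$-admissible} if all the sets $\{\psi\geq0,\ \tau\leq T\}$ are compact and
$$
|\nabla^m\psi|\leq e^L\rho^{-3}\quad(m=1,2,3),\qquad H\psi+|\pd\psi|^2\leq e^LH\tau.
$$
Put $G_\psi=H(\tau+e^\psi)$. We say that $\omega$ satisfies $\cE(\psi,g)$ if $F=0$ on $\{\psi\geq2\}$ and
$$
\|F\|_{G_\psi,g}\leq1,\qquad|F|\leq e^{-0.9g}\qquad\text{on }\{\psi>0\}.
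$$
Fix a smooth increasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{lemma}\label{step}
There are constants $K,C_1$, depending only on $n$ and the size of the matrices, with the following property. Let $\psi$ be $L$-admissible, and let $g$ be a weight with $g(t)\geq K(t+L)$. Let $\omega$ be a connection on $D$ which satisfies $\cE(\psi,g)$ and $|\omega|\leq c_0$. Then there is a connection $\omega'$ which satisfies $\cE(2\psi,g-C_1)$, such that $\omega'=\omega$ on $\{\psi\leq\frac12\}$ and $|\omega'-\omega|\leq e^{-0.9g}$.
\end{lemma}

The point is that the loss $C_1$ does not depend on $L$.

\begin{proof}
\emph{Setup.} Put $\varphi=e^\psi$ and $\beta=1/(3-\psi)$. For $j\geq j_0$ let
$$
\lambda_j=j^{3/2},\quad\sigma_j=j^{-5/4},\quad a_{j_0}=1.1,\quad a_{j+1}=a_j+2\sigma_j.
$$
We take $j_0$ large, so that all $a_j\leq1.5<e^{1/2}$. On $W_j=\{a_j<\varphi<e^3\}$ set
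$$
G_j=H(\lambda_j\varphi+\tau+\beta),\qquad\Phi_j=\lambda_j(\varphi-a_j)+g+\beta+j-C_0,
$$
and let $\|\cdot\|_j$ be the corresponding norm. The constants are chosen in the order $j_0,C_0,K$. We have $H\Phi_j\geq G_j\geq G_\psi$ and
\begin{equation}\label{grad}
|d\varphi|_{G_j}\leq Cj^{-3/4},\qquad|d\tau|_{G_j}+|d\log\beta|_{G_j}\leq C.
\end{equation}
We will construct connections $\omega_j$ on $W_j$, with $|\omega_j|\leq2c_0$, whose curvatures satisfy
\begin{equation}\label{ind}
\|F_j\|_j\leq1,\qquad|F_j|\leq e^{-0.9\Phi_j}.
\end{equation}
Since $F=0$ where $\psi\geq2$, this holds for $\omega_{j_0}=\omega$ if $C_0$ is large in terms of $j_0$.

Put $R=\lambda_je^L(1+\beta)/\rho$ and $\nu=1/(20n)$. Write $X\lesssim Y$ if $X\leq CR^CY$, where $C$ depends only on $n$ and the size of the matrices. On $W_j$ we have $\Phi_j\geq K(\tau+L)+\beta+j-C_0$. So for any given $C$ we can choose $K$ such that
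\begin{equation}\label{absorb}
CR^C\leq e^{\nu\Phi_j/4}\quad\text{on $W_j$, for all $j$.}
\end{equation}
We use this for finitely many values of $C$.

\emph{Least squares.} Assume \eqref{ind}, and drop the index $j$ from $\omega,F,G,\Phi$ and the norm. By \eqref{basic}, the closure of $\cD$ on compactly supported $(0,1)$-forms on $W_j$ has closed range. Let $\cD\mu$ be the orthogonal projection of $-F$ onto this range, and put $V=F+\cD\mu$. Then
$$
\|\mu\|\leq1,\qquad\|V\|\leq1.
$$
The form $V$ has components of degrees $0$ and $2$, the latter being $v=F+\db_\omega\mu$. By orthogonality, the component of $\cD V$ of degree $1$ vanishes. So \eqref{bianchi} gives
\begin{equation}\label{system}
\cD\mu=V-F,\qquad\cD V=\mu\wedge F-F\wedge\mu.
\end{equation}
Set $\mu_j=\mu$ and $\omega_{j+1}=\omega+\mu$. Then $F_{j+1}=v-\mu\wedge\mu$.

\emph{Pointwise estimates.} Put $b=a_j+\sigma_j$. For $x\in W_j$ with $\varphi(x)>b$, let $B$ be the ball about $x$ of radius $\varrho=e^{-\nu\Phi(x)}$. The entries of $G$ and $G^{-1}$, and the first derivatives of $G,\Phi,\varphi,\beta,\tau$, are $\lesssim1$. By \eqref{absorb}, $B\subset W_j$. Moreover, on $B$ the function $\varphi$ varies by less than $\sigma_j$, and $\Phi$, $\lambda_j\varphi$, $\log R$ vary by less than $1$.

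Make $G(x)$ Euclidean by a linear change of coordinates, and dilate a ball inscribed in the image of $B$ to unit size. By \eqref{absorb}, $\cD$ becomes the flat operator $\db+\db^*$ plus an operator with small coefficients, the leading ones being small in $C^1$. The interior $W^{1,p}$ estimates now show the following. If $u\in L^2(B)$ and $|\cD u|\leq C|u|+m$ on $B$ for a constant $m$, then $u$ is continuous and of class $W^{1,2}$ near $x$, and
\begin{equation}\label{ell}
|u(x)|\lesssim\varrho^{-n}\|u\|_{L^2(B)}+\varrho\,m.
\end{equation}
Apply this to the pair $(\mu,V)$, using \eqref{system}. We get $|\mu|\lesssim e^{-0.95\Phi}+e^{-(0.9+\nu)\Phi}$. Hence on $\{\varphi>b\}$
\begin{equation}\label{mu}
|\mu|\leq e^{-(0.9+\nu/2)\Phi},\qquad|\cD V|+|\mu\wedge\mu|\leq e^{-1.8\Phi}.
\end{equation}
For large $K$ the first bound has sum at most $c_0$ over all $j$. So $|\omega_{j+1}|\leq2c_0$ on $W_{j+1}$.

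\emph{Decay of the residual.} Put $\gamma=\lambda_{j+1}-\lambda_j\leq2j^{1/2}$, and
$$
\theta=\exp\bigl(\gamma\max\{\varphi-b,0\}\bigr),\qquad\Phi^+=\Phi+\log\theta\leq1.1\,\Phi.
$$
By \eqref{mu} and \eqref{absorb}, the norms of $\theta\cD V$ and $\theta\mu\wedge\mu$ over $\{\varphi>b\}$ are at most $1$. The form
$$
(\theta-1)\bigl[1-\chi\bigl((\tau+\log\beta)/k\bigr)\bigr]V
$$
has compact support in $W_j$. Apply \eqref{basic} to it and let $k\to\infty$. By \eqref{grad},
$$
\|(\theta-1)V\|\leq\|(\theta-1)\cD V\|+Cj^{-1/4}\|\theta V\|.
$$
Since $\theta$ is bounded, the last norm is finite. For large $j_0$ we conclude that $\|\theta V\|\leq4$.

On $W_{j+1}$ we have $G_{j+1}\leq2G_j$ and
$$
\Phi_{j+1}\leq\Phi^+-\lambda_{j+1}\sigma_j+1\leq\Phi^+-j^{1/4}+1.
$$
Therefore $\|F_{j+1}\|_{j+1}\leq5\cdot2^ne^{1-j^{1/4}}\leq1$. Applying \eqref{ell} to $V$ alone, we also get on $W_{j+1}$
$$
|F_{j+1}|\lesssim e^{0.05\Phi-\Phi^+}+e^{-1.8\Phi}\leq2e^{-0.95\Phi^+}.
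$$
By \eqref{absorb}, this completes the proof of \eqref{ind} for $j+1$.

\emph{The limit.} On $\{\frac12\leq\psi<3\}$ the series $\mu_*=\sum\mu_j$ converges uniformly, and
$$
F(\omega+\mu_*)=0,\qquad|\mu_*|\leq Ce^{-(0.9+\nu/2)(g+\beta)},\qquad\|\mu_*\|_{G_\psi,g}\leq C.
$$
Here $\omega$ again denotes the given connection, and $C$ depends only on $C_0$. Extend $\mu_*$ by zero to $\{\psi\geq3\}$. Since $\mu_*=O((3-\psi)^\infty)$, and $F=0$ for $\psi\geq2$, the equation $F(\omega+\mu_*)=0$ holds on all of $\{\psi>\frac12\}$. Put $\chi_1=\chi(2\psi-1)$ and $\omega'=\omega+\chi_1\mu_*$. Then
\begin{equation}\label{cut}
F(\omega')=(1-\chi_1)F+\db\chi_1\wedge\mu_*+(\chi_1-\chi_1^2)\mu_*\wedge\mu_*.
\end{equation}
This vanishes for $\psi\geq1$. On $\{0<\psi<1\}$ we have $|\db\chi_1|_{G_\psi}\leq C$ and $G_{2\psi}\leq CG_\psi$, so $\|F(\omega')\|_{G_{2\psi},g}\leq C$. Finally $|\db\chi_1|\leq Ce^L\rho^{-3}\leq e^{\nu g/2}$, so $|F(\omega')|\leq Ce^{-0.9g}$.
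\end{proof}

\section{Extension of the connection to the hull}\label{s8}

We first repeat Lemma~\ref{step} to push the curvature into a thin layer.

\begin{lemma}\label{sweep}
There is a constant $K_1\geq1$ with the following property. Let $\psi\leq1$ be $L$-admissible, let $g$ be a weight with $g(t)\geq2K_1(t+L)$, and let $|\omega|\leq c_0/2$. Suppose that
\begin{equation}\label{hyp}
\|F\|_{H\tau,g}\leq1,\qquad|F|\leq e^{-0.9g}\qquad\text{on }\{\psi>0\}.
\end{equation}
Then there is a connection $\omega'$, equal to $\omega$ on $\{\psi\leq0\}$, whose curvature vanishes on $\{\psi\geq e^{-L}\}$ and satisfies \eqref{hyp} with $g-K_1L$ in place of $g$. Moreover $|\omega'-\omega|\leq e^{-0.9(g-K_1L)}$.
\end{lemma}
\begin{proof}
Since $G_\psi\leq e^{3L}H\tau$, condition $\cE(\psi,g-3nL)$ holds. Let $m$ be the least integer with $2^{1-m}\leq e^{-L}$, so that $m\leq4L$. For $0\leq k<m$ the function $2^k\psi$ is $5L$-admissible. Apply Lemma~\ref{step} to these functions in turn. The total loss in the weight is at most $(3n+4C_1)L$. For large $K_1$ the hypotheses of Lemma~\ref{step} hold at each stage, and the stated bounds follow.
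\end{proof}

\begin{prop}\label{extend}
Let $\omega$ be a smooth connection on $B_1$ with $|\omega|\leq c_0/4$ and $F=O(|\rho|^\infty)$. Then there exist $a_*>0$ and a connection $\tilde\omega$ near $0$ such that
$$
\tilde\omega-\omega=O(|\rho|^\infty),\qquad F(\tilde\omega)=O(|\rho|^\infty),\qquad F(\tilde\omega)=O\bigl(\dist(\cdot,Y_{a_*})^\infty\bigr).
$$
\end{prop}
\begin{proof}
We modify $\omega$ on $\Omega$; the other side is treated in the same way. Since $F=O(\rho^\infty)$, there is a weight $g_*$ with $g_*(0)=0$, $g_*'\to\infty$, and $|F|\leq Ce^{-2g_*}$ on $D$. One can take $g_*'(t)=1+\sum_k\chi(t-t_k)$ with $t_k$ increasing fast enough. Note that $e^{-g_*}=O(\rho^\infty)$ and $\|F\|_{H\tau,g_*}<\infty$.

Let $T_0$ be large, depending on $g_*$ and $F$. Choose $a$ so small that $\tau\geq T_0$ on $\Omega\cap B_{2a}$, and take $\Psi$ and $a_*$ from Proposition~\ref{barrier}. Put $T_l=2^lT_0$ and $\epsilon_l=e^{-4T_l}$. Let $\Psi^{(l)}$ be the standard regularization of $\Psi(\cdot+2i\epsilon_l^5)$ at scale $\epsilon_l^5$. It is smooth and psh on $\Omega$, and $|\Psi^{(l)}-\Psi|\leq\epsilon_l/2$. By \eqref{tau}, the function
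$$
\psi_l=\Psi^{(l)}-(1-2^{-l})e^{-0.99\tau}-\epsilon_l\leq1
$$
is psh on $D$. Since $\{\psi_l\geq0\}\subset\{\Psi\geq\epsilon_l/2\}$, it is $L_l$-admissible with $L_l=100T_l$.

Put $K_2=101K_1$. We construct connections $\omega_l$, with $\omega_0=\omega$, such that on $D$
\begin{gather}
\|F_l\|_{H\tau,g_*}\leq e^{K_2T_l},\qquad|F_l|\leq e^{-0.9(g_*-K_2T_l)},\label{o1}\\
F_l=0\quad\text{on }\{\psi_l>0,\ \tau<T_l\}.\label{o2}
\end{gather}
For $l=0$, \eqref{o1} holds because $T_0$ is large, and the set in \eqref{o2} is empty.

Given $\omega_l$, let $g_l$ be the weight which equals $g_*$ on $[T_l,\infty)$ and has derivative $1+\chi(t-T_l+1)(g_*'-1)$. Then $g_l\geq g_*$ and $g_l\geq g_*(T_l)-T_l$. Since $g_*(t)/t\to\infty$, for large $T_0$ we have, for all $l$ and $t$,
\begin{equation}\label{o3}
g_l(t)-2K_2T_l\geq\max\bigl\{2K_1(t+L_l),\ \tfrac12g_*(t)+T_l\bigr\}.
\end{equation}
By \eqref{o1}--\eqref{o3}, Lemma~\ref{sweep} applies to $\psi_l$ and $g_l-K_2T_l$. It gives a connection $\omega_{l+1}$ which satisfies \eqref{o1} for $l+1$, and
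\begin{equation}\label{o4}
|\omega_{l+1}-\omega_l|+|F_{l+1}-F_l|\leq3e^{-0.9(g_*/2+T_l)}.
\end{equation}
In particular all $|\omega_l|\leq c_0/2$. Moreover, $F_{l+1}=0$ on $\{\psi_l\geq\epsilon_l\}$. At a point where $\psi_{l+1}>0$ and $\psi_l<\epsilon_l$, subtraction gives
$$
2^{-l-1}e^{-0.99\tau}\leq3\epsilon_l,
$$
so that $\tau\geq2T_l=T_{l+1}$. This is \eqref{o2} for $l+1$.

By \eqref{o4}, the $\omega_l$ converge to a connection $\tilde\omega$, with $\tilde\omega-\omega$ and $F(\tilde\omega)$ both $O(\rho^\infty)$. Each correction is supported in a subset of $D$ which is closed in $\Omega$, so $\tilde\omega$ extends by $\omega$ outside $D$. At a point where $\Psi>e^{-0.99\tau}$, we have $\psi_l\geq\epsilon_l$ for all large $l$, and hence $F(\tilde\omega)=0$.

Let $\zeta\in Y_{a_*}\cap\Omega$ and $r=\rho(\zeta)$. On the ball $B(\zeta,r^5)$ we have
$$
\Psi\geq r^{0.95}-Cr^{5/4}>(2r)^{0.99}\geq e^{-0.99\tau},
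$$
after decreasing $a_*$. So $F(\tilde\omega)=0$ on this ball. Consequently, if $F(\tilde\omega)\neq0$ at a point at distance $\delta$ from $Y_{a_*}$, then $|\rho|\leq C\delta^{1/5}$ at that point. This gives the last assertion.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s9}

The necessity in Theorem~\ref{t2} is Proposition~\ref{nec}. For $n=3$ it says that b) implies c). Also, a) for $1\times1$ matrices gives b), with $u=-\log A$. It remains to show that (P) implies a) and the Poincar\'e lemma.

\medskip\noindent{\bf Stein neighborhoods.}
Extend $\omega$ by Lemma~\ref{formal}. Make the dilation of section~\ref{s2} so strong that $|\omega|\leq c_0/4$ on $B_1$. Let $\tilde\omega$ and $a_*$ be given by Proposition~\ref{extend}. Put $t_k=2^{-k}$ for $k\geq k_0$, and $a=t_{k_0}$, where $k_0$ is large. The constants below do not depend on $k_0$.

Let $N_k$ be the closed $t_k$-neighborhood of $M_a$, and let $D_k$ be the interior of $\widehat{N_k}$. These open sets are pseudoconvex, decreasing, and contained in $B_{2a}$. By (R), a point of $D_k$ with $\pm\rho>2t_k$ lies in $Y_{a_*}\pm2it_k$. So all of $D_k$ is within distance $2t_k$ of $Y_{a_*}$. Put
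$$
\omega_k=\omega+\chi(|\rho|/t_k-2)(\tilde\omega-\omega).
$$
Then $\omega_k=\omega$ on $N_k$. On $D_k$, both $F_k=F(\omega_k)$ and $\omega_k-\omega_{k-1}$ are $O(t_k^\infty)$.

Let $P$ be the canonical $L^2$ solution operator for $\db$ on $D_k$, and let $\|\cdot\|$ be the $L^2(D_k)$ norm. By \cite[\S4.4]{CS}, $\|P\|\leq Ca$, the operator $\db P$ is bounded, and $f=\db Pf+P\db f$ for forms of positive degree in the domain of $\db$. Also $\vartheta P=0$, where $\vartheta$ is the formal adjoint of $\db$.

\medskip\noindent{\bf The frame.}
Start with $A_{k_0-1}=I$. Given $A_{k-1}$, put $f_k=\db A_{k-1}+A_{k-1}\omega_k$ on $D_k$. Since $a$ is small, a Neumann series solves
$$
U_k=-P(f_k+U_k\omega_k),\qquad\|U_k\|\leq Ca\|f_k\|.
$$
Put $A_k=A_{k-1}+U_k$ and $e_k=\db A_k+A_k\omega_k$. Then $e_k=(I-\db P)(f_k+U_k\omega_k)=P\db e_k$, and
\begin{equation}\label{last}
\db A_k=e_k-A_k\omega_k,\qquad\db e_k=e_k\wedge\omega_k+A_kF_k,\qquad\vartheta e_k=0.
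\end{equation}
Hence $\|e_k\|=O(t_k^\infty)\|A_k\|$. Since $f_{k+1}=e_k+A_k(\omega_{k+1}-\omega_k)$, induction gives
$$
\|A_k\|\leq Ca^n,\quad\|U_{k_0}\|\leq Ca^{n+1},\quad\|e_k\|+\|U_{k+1}\|=O(t_k^\infty).
$$

On the interior of $N_k$, \eqref{last} is an elliptic system for $(A_k,e_k)$ with smooth coefficients independent of $k$. So on the balls $B(x,t_k/2)$, $x\in M_a$,
$$
|\nabla^m(A_k,e_k)|\leq C_ma^nt_k^{-m-n}.
$$
By interpolation with the $L^2$ bounds, all derivatives of $e_k$ and $U_{k+1}$ are $O(t_k^\infty)$ on $M_a$. Thus the $A_k$ converge in $C^\infty(M\cap B_a)$ to a matrix $A$ with $\dbb A=-A\omega$.

On $B_{a/2}$ the matrix $U_{k_0}$ has mean square $O(a^2)$ and gradient $O(1/a)$. Hence $U_{k_0}(0)\to0$, and so $A(0)\to I$, as $k_0\to\infty$. For large $k_0$, $A$ is invertible near $0$. This proves a).

\medskip\noindent{\bf The Poincar\'e lemma.}
Let $f$ be a $\dbb$-closed $(0,q)$-form, $1\leq q\leq n-2$, extended by Lemma~\ref{formal}. Sections~\ref{s7} and \ref{s8} apply with $\omega$, $F(\omega)$, $\db_\omega$ replaced by $f$, $\db f$, $\db$, and with all quadratic terms deleted. Indeed, $\mu$ now has degree $q$ and $V$ has degrees $q\pm1\leq n-1$, so \eqref{basic} is available for both. We obtain forms $f_k$ on $D_k$, equal to $f$ on $N_k$, such that $\db f_k$ and $f_k-f_{k-1}$ are $O(t_k^\infty)$. Put
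$$
u_{k_0-1}=0,\qquad u_k=u_{k-1}+P(f_k-\db u_{k-1}).
$$
Then $e_k=f_k-\db u_k=P\db f_k$ and $u_{k+1}-u_k$ are $O(t_k^\infty)$ in $L^2$. On the interior of $N_k$ we have the elliptic system $\db u_k=f-e_k$, $\vartheta u_k=0$, $\db e_k=\db f$, $\vartheta e_k=0$. As before, the $u_k$ converge in $C^\infty(M\cap B_a)$ to a solution of $\dbb u=f$. Both theorems are proved. \qed

\begin{proof}[Proof of Corollary~\ref{c3}]
Let $0$ be minimal. Its orbit in any neighborhood is open, so (P1) means pseudoconvexity near $0$. By Lemma~\ref{disc}, every $Y_a$ contains a one-sided neighborhood of $0$. So if a local maximum set in $M$ passes through $0$, its translates violate (P2).

Conversely, let $\cL\geq0$ near $0$. By \eqref{tau}, $v_t=-e^{-0.99\tau(\cdot+it)}$ is psh on $\{\rho>-t\}$ near $0$. If $\min_{Y_a}\rho=-t_0<0$ for a small $a$, then $v_t$ violates the maximum principle on $Y_a$ as $t\downarrow t_0$. So $Y_a\subset\ov\Omega$.

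Suppose that (P2) fails. By Lemma~\ref{lms}(i) there is then a local maximum set $X\subset\ov\Omega$ through $0$. We claim that $X\cap M$ is a local maximum set near $0$. If not, a strictly psh $g$ has a strict local maximum on $X\cap M$ at some $x$. Take a small sphere about $x$. For large $K$ and then small $t$, the function $g+Kv_t$ is larger at $x$ than on the part of $X$ in this sphere. So it has a local maximum on $X$, a contradiction. This proves the first statement.

A complex curve is a local maximum set. If $M$ is real analytic and contains no complex curve through $0$, it has finite type near $0$ \cite{DA}. If it is also pseudoconvex, then by Catlin~\cite{Ca1} there are uniformly bounded smooth functions with arbitrarily large complex Hessian on a fixed $M_a$. Adding a small multiple of one of them to a bump function, we see that $M$ contains no local maximum set through $0$.
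\end{proof}

\begin{exa}\label{e9}
Let $M$ be given by \eqref{ex}. Suppose $k<l$, and let $s_0>0$ be small. In the unit ball, the line $z_1=0$, $w=s_0+2is_0^l$ misses $M$. It meets the disc
$$
z_2=0,\quad w=s_0+2is_0^l,\quad|z_1|^2\leq2s_0^{l-k},
$$
which is attached to $M$ and shrinks to $0$ with $s_0$. So (P2) fails.

Suppose $k=l$. Near $0$ the Levi form has the sign of $s^k$, and the orbits are $\{s>0\}$, $\{s=0\}$, $\{s<0\}$. So (P1) holds. Let $X$ be a local maximum set in $B_a$ which misses $M$, and suppose $(z_0,s_0+iy_0)\in X\cap Y_{a'}$ with $a'\ll a$. Projection to the $w$-plane shows that $0<y_0/s_0^k\leq a'^2$. By symmetry assume $s_0,y_0>0$. The set
$$
X\cap\Omega\cap\{|s-s_0|\leq s_0/2,\ y\leq2y_0\}
$$
is compact and contains the given point, since the part of the hull with $s>0$ lies on the pseudoconvex side. The harmonic function $-y-8y_0s_0^{-2}\RE(w-s_0)^2$ is larger at that point than wherever $|s-s_0|=s_0/2$ or $y=2y_0$ on this set. Adding a small multiple of $|\zeta|^2$ gives a strictly psh function with a local maximum on $X$, which is impossible. So (P2) holds.
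\end{exa}

\end{document}
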